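\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\defi}{\mathfrak D}
\newcommand{\Po}{\mathcal P}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Maximal real quartics exist in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{real algebraic varieties, Smith--Thom maximality, quartic hypersurfaces,
Hilbert square}
\subjclass[2020]{Primary: 14P25; Secondary: 14J70, 14C05}

\begin{abstract}
We prove that the Smith--Thom inequality is sharp for nonsingular real quartic
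hypersurfaces of every dimension. The quartics we construct satisfy
$\beta_i(X(\RR))=\sum_p h^{i,p}(X)$ for all $i$, and they carry a complete flag of
maximal linear sections. We deduce sharpness in every dimension for affine quartics
and for quartic double spaces, and we compute the Smith--Thom deficiency of the
Hilbert squares of our examples.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

By the Smith--Thom inequality, the \emph{deficiency}
\[
\defi(X)=\dim H_*(X(\CC);\FF_2)-\dim H_*(X(\RR);\FF_2)
\]
of a real algebraic variety $X$ is never negative. The varieties with $\defi(X)=0$
are called \emph{maximal}.

Kharlamov and R\u asdeaconu \cite{KR} computed the deficiency of the Hilbert square of
a maximal complete intersection of any dimension. Behind such results lies an older
question: do maximal hypersurfaces of a given degree and dimension exist? The answer
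is yes for curves (Harnack \cite{Ha}), for surfaces (Viro \cite{V1}) and for
threefolds (Itenberg and Viro; a detailed proof is given by Demory \cite{De}).
For each fixed dimension, Itenberg and Viro \cite{IV1} proved that the inequality is
asymptotically sharp as the degree grows. They also announced that maximal
hypersurfaces of all degrees and dimensions can be obtained by combinatorial
patchworking \cite{IV2}. This statement has been quoted for twenty years, see
\cite[Theorem 3.1]{Be} and \cite[Section 3.4]{BS}, but as far as we know no proof has
appeared. A footnote in \cite{KR} observes that even for cubics the published
arguments stop in dimension four.

Here we settle the question in degree four.

\begin{thm}\label{main}
For every $n\ge 1$ there exists a maximal real nonsingular quartic hypersurface
$X\subset\PP^{n+1}$. Thus, the largest total $\FF_2$-Betti number of the real locus of
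a nonsingular $n$-dimensional quartic is
\[
\tfrac14\bigl(3^{n+2}+3(-1)^n\bigr)+n+1 .
\]
\end{thm}

Our construction controls the individual Betti numbers, as well as the position of
$X$ with respect to a flag. Since the integral homology of a nonsingular hypersurface
has no torsion, Theorem \ref{main} is contained in the next statement.

\begin{thm}\label{flag}
For every $n\ge1$ there exist a real quartic $X\subset \PP^{n+1}$ and a flag of real
linear subspaces $\PP^1\subset\dots\subset\PP^{n+1}$ whose sections
$X_j=X\cap\PP^{j+1}$, $0\le j\le n$, are nonsingular and have the following
properties:
\begin{itemize}
\item[1)] $\beta_i(X_j(\RR))=\sum_p h^{i,p}(X_j)$ for every $i$.
\item[2)] For $j\ge1$, the real locus of the affine quartic $X_j\setminus X_{j-1}$ has
total Betti number $3^{j+1}+1$. Hence this affine quartic is maximal too.
\end{itemize}
\end{thm}

Explicitly, for $0\le i\le n$ the number $\beta_i(X(\RR))-1$ is the coefficient of
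$s^{4i+4}$ in $(s+s^2+s^3)^{n+2}$. For $n=2,3,4,5$ the Betti numbers are
\[
(2,20,2),\quad (1,31,31,1),\quad (1,22,142,22,1),\quad (1,8,267,267,8,1).
\]
In the terminology of \cite{BS}, the quartics $X_j$ are Hodge-expressive. Their Betti
numbers are those expected of the hypersurfaces announced in \cite{IV2}, and they equal
the upper bounds proved by Renaudineau and Shaw \cite{RS} for primitive patchworking.

\begin{cor}\label{values}
For $n\ge1$, the deficiency of a real nonsingular quartic $X\subset\PP^{n+1}$ takes
every even value from $0$ to $\beta_*(X(\CC))$.
\end{cor}

\begin{cor}\label{double}
For every $n\ge 1$ there is a maximal real double covering of $\PP^{n+1}$ branched
along a nonsingular quartic.
\end{cor}

Theorem \ref{flag} also provides quartics of every dimension to which the formula of
\cite{KR} applies.

\begin{cor}\label{hilb}
Let $X$ be as in Theorem \ref{flag}, with $n\ge2$. Then
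\[
\defi(X^{[2]})=4\sum_{0\le i<\lfloor n/2\rfloor}
\bigl(\lfloor n/2\rfloor-i\bigr)\,h^{i,n-i}(X).
\]
In particular, $X^{[2]}$ is maximal exactly when $n=3$.
\end{cor}

The proof does not use patchworking. It starts from two classical devices. One is the
perturbation of a double hypersurface, see \cite{Bi} for its use in high dimension.
The other is Harnack's idea of keeping one hyperplane in a favourable position
throughout an induction. The difficulty is that each step of such an induction uses up
the structure that made it possible. Our remedy is to work with long sequences of
quartic forms in which two neighbours $G$ and $G'$ satisfy
\[
G+G'=q^2
\]
for a quadratic form $q$. This identity is symmetric in $G$ and $G'$, whereas the
topological condition that we attach to it is not. We show that adding a variable
restores the condition with the roles of $G$ and $G'$ exchanged. A sequence in $m$
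variables therefore gives a sequence in $m+1$ variables, read in the opposite direction
and shorter by one term. In one variable there are sequences of any length.

The method is specific to degree four, see Remark \ref{limits}. We do not prove the
statement announced in \cite{IV2} in any higher degree.

\medskip
\noindent{\bf Notations and conventions:}
\begin{itemize}
\item[1)] Homology and cohomology are taken with coefficients in $\FF_2$. We write
$\beta_i$ for the Betti numbers, $\beta_*$ for their sum, and
$\Po=\sum\beta_it^i$ for the Poincar\'e polynomial of a space or a pair. The generator
of the first cohomology group of a real projective space is denoted by $w$.
\item[2)] All forms are real. A form in $m$ variables is a form in
$x=(x_1,\dots,x_m)$, and an additional variable $x_{m+1}$ is denoted by $u$. Forms of
even degree are viewed as functions on $\RP^{m-1}$ by evaluation on unit vectors, and
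$\{F<0\}$, $\{F\ge0\}$, etc.\ are subsets of $\RP^{m-1}$. On the \emph{affine chart}
$\{x_m\ne0\}=\RR^{m-1}$ we may also normalize by $x_m=1$, which changes no sign.
\item[3)] When the number $m$ of variables is understood, we put
$f^*(t)=t^{m-2}f(1/t)$. We set $e_m=t^{(m-1)/2}$ for odd $m$ and $e_m=0$ for even $m$.
\item[4)] The subspace of $\RR^m$ on which all coordinates of even index vanish is
denoted by $\Lambda_m$. A form is \emph{positive on} $\Lambda_m$ if it is positive on
$\Lambda_m\setminus 0$.
\end{itemize}

\section{Preliminaries}

\subsection{Smith theory}

Let $Y$ be a manifold with a smooth involution, $\Sigma$ its fixed locus, and $\bar Y$
the quotient. For an equivariant triangulation, the transfer identifies
$C_*(\bar Y,\Sigma)$ with the kernel of the projection $C_*(Y)\to C_*(\bar Y)$. This
gives the following form of the Smith sequence (cf.\ \cite[Chapter III]{Br}):
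\begin{equation}\label{smith}
\cdots\to H_i(\bar Y,\Sigma)\to H_i(Y)\to H_i(\bar Y)
\xrightarrow{\ \delta\ }H_{i-1}(\bar Y,\Sigma)\to\cdots .
\end{equation}
It is natural with respect to equivariant maps. For a free involution it is the Gysin
sequence, and $\delta$ is the cap product with the class of the double covering.

\subsection{Subsets of a real projective space}

For a semialgebraic set $S\subset\RP^{m-1}$, put
\[
K_*(S)=\operatorname{Ker}\bigl(H_*(S)\to H_*(\RP^{m-1})\bigr),\qquad
\kappa(S)=\sum_i\dim K_i(S)\,t^i .
\]
The map $H_i(S)\to H_i(\RP^{m-1})$ is nonzero precisely when $w^i|_S\neq0$. Hence it is
nonzero precisely for $0\le i<r(S)$, where $r(S)$ is an integer which we call the
\emph{rank} of $S$ (cf.\ \cite{V2}). Thus
\[
\Po(S)=\kappa(S)+\sum_{0\le i<r(S)}t^i .
\]
A linear embedding into a larger projective space changes neither $K_*(S)$ nor $r(S)$.
We call an inclusion $S\subset T$ \emph{null} if it induces the zero map
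$K_*(S)\to K_*(T)$.

\begin{lem}\label{dual}
Let $S\subset\RP^{m-1}$ be closed and semialgebraic, with complement $U$. Then
$r(U)=m-r(S)$, and $K_i(U)$ is dual to $K_{m-2-i}(S)$, compatibly with inclusions. In
particular, $\kappa(U)=\kappa(S)^*$.
\end{lem}

\begin{proof}
Alexander--Lefschetz duality identifies $H_j(\RP^{m-1})\to H_j(\RP^{m-1},U)$ with the
restriction $H^{m-1-j}(\RP^{m-1})\to H^{m-1-j}(S)$. For $0\le j\le m-1$, the first map
vanishes if and only if $j<r(U)$, and the second if and only if $m-1-j\ge r(S)$. This
gives the rank. For $j=i+1$, the cokernel of the first map is $K_i(U)$, and that of the
second is dual to $K_{m-2-i}(S)$.
\end{proof}

A quartic form $F$ is \emph{regular} if $\{F=0\}$ has no real singular point. In this
case $\{F\ge0\}$ and $\{F\le0\}$ are compact manifolds with boundary, so they are
homotopy equivalent to their interiors. All forms close to $F$ are regular, and their
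sign regions are obtained from those of $F$ by a small isotopy.

\begin{defn}
A regular quartic form $F$ in $m$ variables is \emph{based} if each class in
$K_*(\{F>0\})$ and in $K_*(\{F<0\})$ is represented by a cycle lying in the affine
chart.
\end{defn}

Finitely many cycles suffice to check this property. It is therefore preserved by small
perturbations of $F$. It is also preserved by rescaling $x_m$.

\begin{lem}\label{based}
Let $F$ be a regular quartic form in $m\ge2$ variables and $\Pi=\{x_m=0\}$. Then $F$ is
based if and only if the inclusion $S\cap\Pi\subset S$ is null both for $S=\{F\ge0\}$
and for $S=\{F\le 0\}$.
\end{lem}

\begin{proof}
Let $S=\{F\ge0\}$. By Lemma \ref{dual}, the map
$K_*(\{F<0\}\setminus\Pi)\to K_*(\{F<0\})$ is onto if and only if
$K_*(S)\to K_*(S\cup\Pi)$ is injective. By the Mayer--Vietoris sequence, the kernel of
the latter map is the image of $K_*(S\cap\Pi)$. The same argument applies to $-F$.
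\end{proof}

\subsection{Elementary computations}

We define Laurent polynomials $\nu_m$ and $\theta_m$ in $t$ by $\nu_1=\theta_1=0$ and
\begin{equation}\label{rec}
\theta_{m+1}=\sigma_m-\theta_m,\qquad
\nu_{m+1}=\theta_{m+1}+\nu_m^*+t\theta_m+e_m,
\end{equation}
where $\sigma_m=\nu_m+\nu_m^*$. The star on a polynomial with index $m$ always refers
to $m$ variables.

\begin{lem}\label{poly}
For $t=s^4$ we have $(s+s^2+s^3)^m=A_0+sA_1+s^2A_2+s^3A_3$, where
\begin{align*}
A_0&=t\sigma_m+e_{m+1}, & A_1&=t\sigma_m+(1-t)\theta_m^*+e_m,\\
A_2&=\nu_m^*+t\nu_m+e_m, & A_3&=\sigma_m+(t-1)\theta_m+e_m .
\end{align*}
Moreover, $\sigma_{m+1}(1)+\sigma_m(1)+1=3^m$.
\end{lem}

\begin{proof}
For $m=1$ we have $A_0=0$ and $A_1=A_2=A_3=1$. Relations \eqref{rec} give
\[
\nu_{m+1}=A_3+\nu_m^*,\qquad \nu^*_{m+1}=A_1+t\nu_m,\qquad
\theta^*_{m+1}=t(\sigma_m-\theta_m^*),
\]
and therefore $\sigma_{m+1}=A_1+A_2+A_3-e_m$. Let $A_i'$ denote the four expressions
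for the index $m+1$. Substituting, and using $e_{m+2}=te_m$, we find
\begin{align*}
A_0'&=t(A_1+A_2+A_3), & A_1'&=A_0+t(A_2+A_3),\\
A_2'&=A_0+A_1+tA_3, & A_3'&=A_0+A_1+A_2 .
\end{align*}
This is the rule of multiplication by $s+s^2+s^3$, so the first assertion follows by
induction. The second is the value at $t=1$ of the identity
$\sigma_{m+1}+e_m+A_0=A_0+A_1+A_2+A_3$.
\end{proof}

\begin{defn}
A quartic form $F$ in $m$ variables is \emph{standard} if it is regular and
\[
r(\{F<0\})=\lfloor m/2\rfloor,\qquad \kappa(\{F<0\})=\nu_m .
\]
\end{defn}

By Lemma \ref{dual}, a standard form satisfies $r(\{F>0\})=\lceil m/2\rceil$ and
$\kappa(\{F>0\})=\nu_m^*$. Small perturbations and linear changes of variables keep a
form standard.

\begin{lem}\label{hodge}
Let $F$ be a standard form in $m\ge2$ variables that defines a nonsingular quartic
$X\subset\PP^{m-1}$. Then $\beta_i(X(\RR))=\sum_ph^{i,p}(X)$ for every $i$.
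\end{lem}

\begin{proof}
Consider the Mayer--Vietoris map
\[
H_i(\{F\le0\})\oplus H_i(\{F\ge0\})\to H_i(\RP^{m-1}).
\]
Its kernel consists of the two groups $K_i$, with one more dimension when
$i<\lfloor m/2\rfloor$. Its cokernel is nonzero exactly for
$\lceil m/2\rceil\le i\le m-1$. Hence
\[
\Po(X(\RR))=\sigma_m+e_{m-1}+\sum_{i=0}^{m-2}t^i=t^{-1}A_0+\sum_{i=0}^{m-2}t^i .
\]
By Griffiths' theorem \cite{Gr}, the primitive Hodge number
$h^{i,m-2-i}_{\rm prim}(X)$ is the dimension of the Jacobian ring of $F$ in degree
$4i+4-m$. This is the coefficient of $s^{4i+4}$ in $(s+s^2+s^3)^m$. By Lemma
\ref{poly}, it equals the coefficient of $t^i$ in $t^{-1}A_0$. The powers of the
hyperplane class account for the remaining summands.
\end{proof}

\section{Doubling construction of quartics over the reals}

\subsection{Good pairs}

Let $G$ be a quartic form and $q$ a quadratic form in $m$ variables. We call
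$G'=q^2-G$ the \emph{partner} of $G$. The open set $V=\{G>0\}$ contains the open
subsets
\[
U_-=\{G>0,\ q<\sqrt G\},\qquad U_+=\{G>0,\ q>-\sqrt G\},
\]
which we also denote by $U_\pm(G,q)$. They satisfy
\begin{equation}\label{cover}
U_-\cup U_+=V,\qquad U_-\cap U_+=\{G'<0\}.
\end{equation}

\begin{defn}\label{good}
The pair $(G,q)$ is \emph{good} if the following conditions hold.
\begin{itemize}
\item[(G1)] The forms $G$ and $G'$ are standard.
\item[(G2)] There is a closed ball $B$ in the affine chart such that $q<0$ and $G'>0$
on $B$, and each class in $K_*(\{G>0\})$ and in $K_*(\{G<0\})$ is represented by a
cycle lying in $B$.
\item[(G3)] $r(U_-)=\lceil m/2\rceil$, $\;r(U_+)=\lfloor m/2\rfloor$, and
$\kappa(U_+)=\theta_m$.
\end{itemize}
\end{defn}

For $m=1$, the projective space and the ball are one point. In this case any pair with
$G>0$, $G'>0$ and $q<0$ is good, since $U_-$ is a point and $U_+$ is empty.

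\begin{lem}\label{pieces}
A good pair has the following properties.
\begin{itemize}
\item[1)] The inclusion $U_+\subset V$ is null.
\item[2)] If $i<\lfloor m/2\rfloor$, then every class in $H_i(V)$ represented by a cycle
disjoint from $B$ comes from $H_i(U_+)$.
\item[3)] $\kappa(U_-)=\theta_{m+1}$.
\end{itemize}
\end{lem}

\begin{proof}
On $B\cap V$ we have $q<-\sqrt G$. Thus $B\cap V\subset U_-$ and
$U_+\subset V\setminus B$.

By (G2), a class in $K_*(\{G\le0\})$ is represented by a cycle in $B$. This cycle bounds
in $\RP^{m-1}$, hence in the contractible set $B$. So
$\{G\le0\}\subset\{G\le0\}\cup B$ is null. By Lemma \ref{dual}, the inclusion
$V\setminus B\subset V$ is null too, which gives 1).

Let $\gamma\in H_i(V\setminus B)$ with $i<r(U_+)$. Choose $\gamma'\in H_i(U_+)$ with
the same image in $H_i(\RP^{m-1})$. Then $\gamma-\gamma'$ belongs to
$K_i(V\setminus B)$, so it vanishes in $V$. This gives 2).

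Finally, $H_*(U_-)\to H_*(V)$ is onto, because its image contains $K_*(V)$ by (G2), and
$r(U_-)=r(V)$ by (G3). The Mayer--Vietoris sequence of \eqref{cover} now yields
\[
\Po(U_-)+\Po(U_+)=\Po(V)+\Po(\{G'<0\}).
\]
The contributions of the ranks cancel, and we obtain
$\kappa(U_-)=\nu_m^*+\nu_m-\theta_m=\theta_{m+1}$.
\end{proof}

\subsection{The Betti numbers of a double}

\begin{prop}\label{doubling}
If $(G,q)$ is a good pair in $m$ variables, then
\[
D(x,u)=(u^2+q(x))^2-G(x)
\]
is a standard form in $m+1$ variables.
\end{prop}

\begin{proof}
Since $D(0,u)=u^4$, every real point of $\{D=0\}$ has $x\neq0$. At a singular one we
have $u(u^2+q)=0$. If $u=0$, then $x$ is a singular zero of $G'$. If $u^2+q=0$, then $x$
is a singular zero of $G$. Both cases are excluded by (G1), so $D$ is regular.

The involution $u\mapsto-u$ acts on $Y=\{D<0\}$ with fixed locus $\Sigma=\{G'<0\}$.
Normalizing by $|x|=1$ and setting $\lambda=u^2$, we identify the quotient with
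\[
\bar Y=\{(x,\lambda)\in V\times[0,\infty):\ |\lambda+q(x)|<\sqrt{G(x)}\}.
\]
The projection of $\bar Y$ to $V$ has image $U_-$ and convex fibers, and it has the
continuous section $\lambda=\max(0,-q)$ over $U_-$. Hence $\bar Y\to U_-$ is a homotopy
equivalence. It is the identity on $\Sigma$, so by excision
\[
H_*(\bar Y,\Sigma)=H_*(U_-,\Sigma)=H_*(V,U_+).
\]

We claim that $H_*(Y)\to H_*(U_-)$ is onto. Let $I$ be its image. Cycles in $\Sigma$
lift to $Y$ by $u=0$, and cycles in $B\cap V$ lift by $x_m=1$, $u=\sqrt{-q}$. Given
$\alpha\in K_*(U_-)$, condition (G2) allows us to subtract from $\alpha$ a cycle in
$B\cap V$ so that the difference vanishes in $H_*(V)$. By the Mayer--Vietoris sequence,
this difference comes from $\Sigma$. Thus $K_*(U_-)\subset I$. Since
$r(\Sigma)=\lfloor m/2\rfloor$ and $r(U_-)=\lceil m/2\rceil$, the claim is proved,
except in degree $k$ when $m=2k+1$.

To treat this degree, we compute the map $\delta$ of \eqref{smith}. Let
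$\widetilde U_-$ be the preimage of $U_-$ in the unit sphere. The map
\[
\widetilde U_-\to Y,\qquad x\mapsto \bigl[\,x:\sqrt{\max(0,-q(x))}\,\bigr],
\]
is equivariant with respect to the antipodal involution, and it covers the section
above. By naturality, $\delta(\alpha)$ is the image of $\alpha\cap w$ in $H_*(V,U_+)$.
For $\alpha\in H_k(U_-)$, the class $\alpha\cap w$ has degree
$k-1<\lfloor m/2\rfloor$. It is represented by a cycle in the hyperplane $\{x_m=0\}$,
which misses $B$. By Lemma \ref{pieces}\,2), we get $\delta(\alpha)=0$, and the claim
follows.

The projection $Y\to U_-$ pulls $w$ back to $w$. The claim therefore gives
$r(Y)=r(U_-)=\lfloor (m+1)/2\rfloor$. By \eqref{smith}, it also gives
$\Po(Y)=\Po(U_-)+\Po(V,U_+)$. Lemma \ref{pieces}\,1) and (G3) show that
$\Po(V,U_+)=\nu_m^*+e_m+t\theta_m$. With Lemma \ref{pieces}\,3) we conclude that
\[
\kappa(Y)=\theta_{m+1}+\nu_m^*+t\theta_m+e_m=\nu_{m+1}.\qedhere
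\]
\end{proof}

\subsection{Extension of good pairs}

\begin{prop}\label{extension}
Let $(G,q)$ be a good pair in $m$ variables. Let $E$ be a standard based form in $m+1$
variables, positive on $\Lambda_{m+1}$, with $E(x,0)=G(x)$. Let $p$ be a quadratic form
in $m+1$ variables with $p(x,0)=q(x)$, and let $\ell$ be a linear form in $x$. Put
\[
Q_M=-p-(Mu-\ell)^2 .
\]
Then the pair $(E,Q_M)$ is good for all sufficiently large $M$.
\end{prop}

\begin{proof}
\emph{Condition} (G1). After the linear substitution $u\mapsto(u+\ell)/M$, the pair
$(E,Q_M)$ converges, as $M\to\infty$, to the pair
\begin{equation}\label{limit}
\bigl(G(x),\,-q(x)-u^2\bigr).
\end{equation}
The partners converge to the form $D$ of Proposition \ref{doubling}. Hence they are
standard for large $M$.

\smallskip
\emph{Condition} (G2). Since $E$ is based, some closed ball in the chart $u=1$ contains
cycles that span $K_*(\{E>0\})$ and $K_*(\{E<0\})$. On this ball $Q_M$ tends uniformly
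to $-\infty$. So $Q_M<0$ and $Q_M^2-E>0$ there for large $M$.

\smallskip
\emph{Condition} (G3) \emph{for $U_+$}. To any pair $(F,Q)$ in $m+1$ variables we attach
the function $\Phi=(\lambda-Q)^2-F$ on $\RP^m\times[0,\infty)$. The set $\{\Phi<0\}$
projects onto $U_+(F,Q)$ with convex fibers and with the section $\lambda=\max(0,Q)$.
This projection is thus a homotopy equivalence.

For the pair \eqref{limit} we have $\Phi=(\lambda+u^2+q)^2-G$. This polynomial is
weighted homogeneous, so all its partial derivatives vanish at a singular zero. At such
a point $\lambda+u^2+q=0$ and $G=dG=0$. Since $G$ is regular, this forces $x=0$ and
$\lambda=-u^2<0$. Hence $\Phi$ has no singular zero on $\RP^m\times[0,\infty)$. Its
restriction to the boundary is $D$, which has none either. For pairs close to
\eqref{limit}, the sets $\{\Phi\le0\}$ stay in a fixed compact set, so the sets
$\{\Phi<0\}$ are isotopic to each other.

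Consequently, for large $M$ the set $U_+(E,Q_M)$ has the same invariants $r$ and
$\kappa$ as the set $U_+$ of the pair \eqref{limit}. The latter is
$\{G>0,\ u^2<\sqrt G-q\}$, and it deformation retracts onto $U_-(G,q)\subset\{u=0\}$.
Its rank is $\lceil m/2\rceil=\lfloor(m+1)/2\rfloor$, and its polynomial $\kappa$ is
$\theta_{m+1}$ by Lemma \ref{pieces}\,3).

\smallskip
\emph{Condition} (G3) \emph{for $U_-$}. Put $\widehat V=\{E>0\}$. We have
\[
\{Q_M^2-E<0\}\subset U_-(E,Q_M)\subset\widehat V .
\]
If $m$ is odd, both outer sets have rank $(m+1)/2$ and we are done. If $m=2k$, then
$r(\widehat V)=k+1$, and we must find a $k$-cycle in $U_-(E,Q_M)$ that is nontrivial in
$\RP^m$.

In the rest of the proof, $V$, $U_+$ and $B$ refer to $(G,q)$, and we view $V$ as the
closed hypersurface $\widehat V\cap\{u=0\}$ of $\widehat V$. The projective $k$-plane
$L=\PP(\Lambda_{m+1})$ lies in $\widehat V$ and meets $V$ transversally along
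$L_0=\PP(\Lambda_m)$. As $m$ is even, $L_0$ lies in $\{x_m=0\}$ and misses $B$. By
Lemma \ref{pieces}\,2), its class vanishes in $H_{k-1}(V,U_+)$. For the closed set
$C=V\setminus U_+$, the Thom isomorphism
\[
H_k(\widehat V,\widehat V\setminus C)\cong H_{k-1}(V,U_+)
\]
takes $[L]$ to $[L_0]$. Hence $L$ is homologous in $\widehat V$ to a cycle whose
support $T$ is a compact subset of $\widehat V\setminus C$.

Since $T\cap V\subset U_+$, the inequality $-p<\sqrt E$ holds on an open neighbourhood
of $T\cap V$ in $T$. There $Q_M\le -p<\sqrt E$ for every $M$. The rest of $T$ is a
compact subset of $\{u\ne0\}$, on which $Q_M<0$ for large $M$. So
$T\subset U_-(E,Q_M)$ for large $M$, as required.
\end{proof}

\subsection{A special hyperplane section}

Proposition \ref{extension} requires a based extension of $G$. Such extensions will be
built from the partner of $G$.

\begin{lem}\label{special}
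Let $(G,q)$ be a good pair in $m$ variables, with partner $G'$, and put
\begin{equation}\label{R}
R_N=\bigl(q+u(2Nx_m-u)\bigr)^2-G' .
\end{equation}
Then $R_N(x,0)=G(x)$. If $N$ is sufficiently large and $R_N$ is regular, then $R_N$ is
based.
\end{lem}

\begin{proof}
The first assertion is the identity $q^2-G'=G$. For the second, we work in the chart
$x_m=1$ over the ball $B$, where $q<0$ and $G'>0$. Take $N>0$ with $N^2>\max_B|q|$, and
set
\[
a(x)=N-\sqrt{N^2+q(x)}>0,\qquad x\in B.
\]
As $u$ grows from $-\infty$ to $a(x)$, the quantity $q+u(2N-u)$ grows from $-\infty$ to
$0$. Hence $R_N(x,u)$ decreases from $+\infty$ to $-G'(x)<0$.

A cycle in $B\cap\{G<0\}$ can therefore be moved inside $\{R_N<0\}$, by increasing $u$,
from $u=0$ to the graph of $a$. This graph is a contractible subset of $\{R_N<0\}$.
Likewise, a cycle in $B\cap\{G>0\}$ can be moved inside $\{R_N>0\}$ to
$B\times\{-c\}$, which for large $c$ is a contractible subset of $\{R_N>0\}$. By (G2),
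the inclusions
\[
\{G\le0\}\subset\{R_N\le0\},\qquad \{G\ge0\}\subset\{R_N\ge0\}
\]
are null, and Lemma \ref{based} applies.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{flag}}

\subsection{Reversal of links}

We call a form in $m$ variables \emph{admissible} if it is standard, based, and
positive on $\Lambda_m$. An \emph{extension} of $F$ is a form $E$ in $m+1$ variables
with $E(x,0)=F(x)$. In the next definition and proposition, the subscript $0$ denotes
restriction to $x_m=0$.

\begin{defn}
Let $G$ and $H$ be admissible forms in $m$ variables. A \emph{link} $G\to H$ is a
quadratic form $q$ such that:
\begin{itemize}
\item[(L1)] $G+H=q^2$, and $q\le0$ on $\Lambda_m$;
\item[(L2)] the pair $(G,q)$ is good;
\item[(L3)] if $m\ge2$, the pair $(H_0,q_0)$ is good.
\end{itemize}
\end{defn}

Note that (L2) concerns the source of the link, while (L3) concerns its target.

\begin{prop}\label{reversal}
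Let $G\to H$ be a link in $m$ variables.
\begin{itemize}
\item[1)] The form $G$ has an admissible extension.
\item[2)] For each admissible extension $E$ of $H$, there exist an admissible extension
$E'$ of $G$ and a link $E\to E'$.
\end{itemize}
\end{prop}

\begin{proof}
Let $q$ be the link, and put $\tilde q=-q-N^2x_m^2$. The pair $(H,\tilde q)$ is good for
large $N$. For $m=1$ this follows from the observation after Definition \ref{good}. For
$m\ge2$ it follows from Proposition \ref{extension}, applied to the good pair
$(H_0,q_0)$ and the extension $H$, with $p=q$ and $\ell=0$.

The form \eqref{R} can be written as
\[
R_N=\bigl((u-Nx_m)^2+\tilde q\bigr)^2-H .
\]
Thus, for large $N$, it is standard by Proposition \ref{doubling}, and it is a based
extension of $G$ by Lemma \ref{special}. We fix such an $N$.

If $m$ is odd, then $u=0$ on $\Lambda_{m+1}$, so $R_N=G$ there. If $m$ is even, then
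$x_m=0$ and $q\le0$ on $\Lambda_{m+1}$, so there
\[
R_N=(q-u^2)^2-H\ge G+u^4 .
\]
In both cases $R_N$ is positive on $\Lambda_{m+1}$. This proves 1).

For 2), apply Proposition \ref{extension} to the good pair $(H,\tilde q)$ and the
extension $E$, with $p=\tilde q$ and $\ell=Nx_m$. It shows that $(E,Q)$ is good for
large $M$, where
\[
Q=-\tilde q-(Mu-Nx_m)^2=q+Mu(2Nx_m-Mu).
\]
Put $E'=Q^2-E$. Then $Q(x,0)=q$ and $E'(x,0)=q^2-H=G$. As $M\to\infty$, the forms
$E'(x,u/M)$ converge to $R_N$. Admissibility is an open condition, and it is invariant
under rescaling $u$. Hence $E'$ is admissible for large $M$.

It remains to see that $Q$ is a link $E\to E'$. On $\Lambda_{m+1}$, the form $Q$ equals
$q$ or $q-M^2u^2$, according to the parity of $m$. So (L1) holds. Condition (L2) was
obtained above. Condition (L3) asks that $(G,q)$ be good, which is condition (L2) for
the link $G\to H$.
\end{proof}

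\begin{cor}\label{chains}
Let $F_0\to F_1\to\dots\to F_l$ be a chain of links in $m$ variables, with $l\ge1$. Then
there is a chain of links $E_{l-1}\to\dots\to E_1\to E_0$ in $m+1$ variables in which
each $E_j$ is an admissible extension of $F_j$.
\end{cor}

\begin{proof}
Part 1) of Proposition \ref{reversal}, applied to $F_{l-1}\to F_l$, gives $E_{l-1}$. For
$j=l-1,\dots,1$, part 2), applied to $F_{j-1}\to F_j$ and $E_j$, gives $E_{j-1}$ and a
link $E_j\to E_{j-1}$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{flag}]
In one variable, the form $2x_1^4$ is admissible, and $q=-2x_1^2$ is a link from this
form to itself. Start with a chain of $n+1$ such links and apply Corollary
\ref{chains} $n+1$ times. The result is a form $F$ in $n+2$ variables whose restrictions
\[
F^{(m)}=F(x_1,\dots,x_m,0,\dots,0),\qquad 1\le m\le n+2,
\]
are all admissible. After a small generic perturbation of $F$ they remain admissible,
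and the quartics $X_{m-2}\subset\PP^{m-1}$ that they define for $m\ge 2$ are nonsingular
over $\CC$. Lemma \ref{hodge} gives Theorem \ref{flag}\,1), and with it the maximality
of $X=X_n$. The coefficients of $(s+s^2+s^3)^{n+2}$ in degrees divisible by $4$ sum to
$\frac14(3^{n+2}+3(-1)^n)$, which gives the number in Theorem \ref{main}.

To prove 2), let $m=j+2$, $\Pi=\{x_m=0\}$ and $S_\pm=\{\pm F^{(m)}\ge0\}$. The inclusions
$S_\pm\cap\Pi\subset S_\pm$ are null by Lemma \ref{based}, and $r(S_\pm\cup\Pi)=m-1$.
The Mayer--Vietoris sequence therefore gives
\[
\dim K_*(S_\pm\cup\Pi)=\dim K_*(S_\pm)+\dim K_*(S_\pm\cap\Pi)+r(S_\pm)-r(S_\pm\cap\Pi).
\]
By Lemma \ref{dual}, the left-hand side is the dimension of the reduced homology of
$\{\pm F^{(m)}<0\}\setminus\Pi$. Since the affine chart is contractible, the reduced
homology of $(X_j\setminus X_{j-1})(\RR)$ is the direct sum of these two groups. The
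forms $F^{(m)}$ and $F^{(m-1)}$ being standard, its dimension is
\[
\sigma_m(1)+\sigma_{m-1}(1)+1=3^{j+1},
\]
by Lemma \ref{poly}. On the other hand, the complex locus of $X_j\setminus X_{j-1}$ is
homotopy equivalent to a wedge of $3^{j+1}$ spheres, see \cite{Di}.
\end{proof}

\begin{rmk}\label{limits}
The relation $G+G'=q^2$ makes sense in every even degree. Degree four is used in the
passage from $q$ to $q+u(2Nx_m-u)$. This expression is quadratic in $u$, so the new
hypersurface arises from a single doubling. In higher degree one would also have to
control the intermediate coefficients of a polynomial in $u$, and we do not know how to
reproduce them from one dimension to the next.
\end{rmk}

\section{Proof of Corollaries \ref{values}, \ref{double} and \ref{hilb}}

In this section $m=n+2$, and $F$ is the standard form constructed above, which defines
the maximal quartic $X\subset\PP^{n+1}$.

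\begin{proof}[Proof of Corollary \ref{values}]
Join $F$ to $x_1^4+\dots+x_m^4$ by a generic path of real forms. The path contains
finitely many singular quartics, each with a single real nondegenerate double point. At
each of them the real locus undergoes a Morse modification, which changes its total
Betti number by at most $2$. The deficiency of a nonsingular member is even. It equals
$0$ at one end of the path and $\beta_*(X(\CC))$ at the other.
\end{proof}

\begin{proof}[Proof of Corollary \ref{double}]
Let $W$ be the covering $y^2=F(x)$. Its real locus is the double of the manifold
$\{F\ge0\}$, so
\[
\beta_*(W(\RR))=2\beta_*(\{F\ge0\})=\sigma_m(1)+2\lceil m/2\rceil .
\]
The proof of Lemma \ref{hodge} gives $\beta_*(X(\RR))=\sigma_m(1)+2\lfloor m/2\rfloor$.
Thus $\beta_*(W(\RR))=\beta_*(X(\RR))+1-(-1)^m$.

The manifold $W(\CC)$ is diffeomorphic to a generic hyperplane section of the cone over
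the second Veronese image of $\PP^{m-1}$, with the vertex removed. By the Lefschetz
theorem for smooth quasi-projective varieties \cite[Part II, 1.2]{GM}, it has the
homology of $\PP^{m-1}(\CC)$ below the middle degree. Poincar\'e duality and the
relation $\chi(W(\CC))=2m-\chi(X(\CC))$ then give
$\beta_*(W(\CC))=\beta_*(X(\CC))+1-(-1)^m$. Hence $\defi(W)=\defi(X)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hilb}]
Put $k=\lfloor n/2\rfloor$. According to \cite[Theorem 1.2]{KR}, every maximal real
nonsingular complete intersection $X$ of dimension $n\ge2$ satisfies
\[
\defi(X^{[2]})=4\sum_{l=1}^{k}\sum_{i=0}^{l-1}\bigl(\beta_i(X(\RR))-1\bigr).
\]
For $i<k$, Theorem \ref{flag} gives $\beta_i(X(\RR))-1=h^{i,n-i}(X)$, and the formula
follows. This Hodge number is the coefficient of $s^{4i+4}$ in $(s+s^2+s^3)^{n+2}$, so
it vanishes if and only if $4i+4<n+2$. Therefore $\defi(X^{[2]})=0$ if and only if
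$4k<n+2$. For $n\ge2$ this means $n=3$.
\end{proof}

\begin{thebibliography}{IV2}

\bibitem[Be]{Be} B. Bertrand, \emph{Asymptotically maximal families of hypersurfaces in
toric varieties}, Geom. Dedicata 118 (2006), 49--70; arXiv:math/0504482.

\bibitem[Bi]{Bi} F. Bihan, \emph{Asymptotiques de nombres de Betti d'hypersurfaces
projectives r\'eelles}, arXiv:math/0312259.

\bibitem[Br]{Br} G. E. Bredon, \emph{Introduction to compact transformation groups},
Academic Press, 1972.

\bibitem[BS]{BS} E. Brugall\'e, F. Schaffhauser, \emph{Maximality of moduli spaces of
vector bundles on curves}, arXiv:2111.10959.

\bibitem[De]{De} A. Demory, \emph{Four families of maximal real algebraic hypersurfaces
in $\mathbb{RP}^4$}, arXiv:2310.18086.

\bibitem[Di]{Di} A. Dimca, \emph{Singularities and topology of hypersurfaces},
Springer, 1992.

\bibitem[GM]{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer,
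1988.

\bibitem[Gr]{Gr} P. Griffiths, \emph{On the periods of certain rational integrals, I,
II}, Ann. of Math. 90 (1969), 460--541.

\bibitem[Ha]{Ha} A. Harnack, \emph{\"Uber die Vieltheiligkeit der ebenen algebraischen
Curven}, Math. Ann. 10 (1876), 189--198.

\bibitem[IV1]{IV1} I. Itenberg, O. Viro, \emph{Asymptotically maximal real algebraic
hypersurfaces of projective space}, Proceedings of the G\"okova Geometry-Topology
Conference 2006, International Press, 2007, 91--105.

\bibitem[IV2]{IV2} I. Itenberg, O. Viro, \emph{Maximal real algebraic hypersurfaces of
projective space}, announced, unpublished.

\bibitem[KR]{KR} V. Kharlamov, R. R\u asdeaconu, \emph{On the Smith--Thom deficiency of
Hilbert squares}, J. Topol. 17 (2024), no. 2; arXiv:2310.19120.

\bibitem[RS]{RS} A. Renaudineau, K. Shaw, \emph{Bounding the Betti numbers of real
hypersurfaces near the tropical limit}, arXiv:1805.02030.

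\bibitem[V1]{V1} O. Viro, \emph{Construction of $M$-surfaces}, Funktsional. Anal. i
Prilozhen. 13 (1979), no. 3, 71--72.

\bibitem[V2]{V2} O. Viro, \emph{Mutual position of hypersurfaces in projective space},
Amer. Math. Soc. Transl. Ser. 2, vol. 186, 1998.

\end{thebibliography}

\end{document}
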